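\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand\eps{\varepsilon}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\A{\mathbf{A}}
\newcommand\G{\mathbf{G}}
\newcommand\M{\mathbf{M}}
\newcommand\N{\mathbf{N}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\BS{\mathbf{S}}
\newcommand\X{\mathbf{X}}
\newcommand\Y{\mathbf{Y}}
\newcommand\one{\mathbf{1}}
\newcommand\MP{\mathrm{MP}}
\newcommand\cir{\mathrm{circ}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The circular and Marchenko--Pastur laws]{On the equivalence of the circular and Marchenko--Pastur laws for random matrices with iid rows}
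\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X_n$ be an $n\times n$ matrix whose rows are iid copies of a random vector $x$, with arbitrary dependence among the coordinates and with $\E\|x\|^2\to1$. We prove that the eigenvalues of $\X_n$ obey the circular law if and only if its singular values obey the Marchenko--Pastur law. No density, anti-concentration bound, higher moment or rate of convergence is assumed, and the circular law persists under perturbations of low rank. The proof rests on an uncertainty principle for approximate eigenvectors and uses no Littlewood--Offord theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be an $n\times n$ complex matrix with eigenvalues $\lambda_1,\dots,\lambda_n$, listed with algebraic multiplicity. Its \emph{empirical spectral distribution} (ESD) is
$$\mu_{\M}:=\frac1n\sum_{i=1}^n\delta_{\lambda_i}.$$
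We say that a sequence of random matrices \emph{obeys the circular law} if the ESDs converge weakly, in probability, to the uniform distribution $\mu_\cir$ on the unit disk.

For matrices with iid Gaussian entries of variance $1/n$, the law was derived from exact formulas by Ginibre and Mehta in the complex case and by Edelman in the real case; see the survey \cite{BC}. For other distributions one follows Girko \cite{G} and studies the potential $\frac1n\log|\det(\M-z)|$. After work of Bai \cite{B}, G\"otze and Tikhomirov \cite{GT}, and Pan and Zhou \cite{PZ}, this led to the following result, in which $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{theorem}[Tao--Vu, \cite{TV}]\label{thm:TV}
Let the entries of $\X_n$ be iid copies of $\xi/\sqrt n$, where $\E\xi=0$ and $\E|\xi|^2=1$. Let $\N_n$ be deterministic, with $\rank\N_n=o(n)$ and $\|\N_n\|_2^2=O(n)$. Then $\mu_{\X_n+\N_n}\to\mu_\cir$ almost surely.
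\end{theorem}

Write $\sigma_1(\M)\ge\dots\ge\sigma_n(\M)$ for the singular values of $\M$. We say that $\X_n$ \emph{obeys the Marchenko--Pastur law} if $\mu_{\X_n^*\X_n}$ converges weakly, in probability, to
$$\mu_\MP(du):=\frac1{2\pi}\sqrt{\frac{4-u}{u}}\,\one_{(0,4)}(u)\,du .$$
It has been known since \cite{MP} that this law tolerates a great deal of dependence inside the rows. The following version extends results of Bai and Zhou \cite{BZ} and of Pajor and Pastur \cite{PP}.

\begin{theorem}[Yaskov, \cite{Y1}]\label{thm:Y}
Let the rows of $\X_n$ be iid copies of a real row vector $x$. Suppose that $x\A_nx^*-\frac1n\tr\A_n\to0$ in probability for every sequence of complex matrices $\A_n$ of bounded spectral norm. Then $\X_n$ obeys the Marchenko--Pastur law.
\end{theorem}

The obstacle to a circular law of this generality is that
$\log|\det(\X_n-z)|=\sum_j\log\sigma_j(\X_n-z)$. A single exponentially small singular value can change the limiting ESD, although it is invisible in the limiting distribution of the singular values.

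\section{Universality of random matrices with iid rows}

We show that this obstacle never arises for a matrix with iid rows and bounded second moment that obeys the Marchenko--Pastur law.

\subsection{Dependent entries}
Nguyen and O'Rourke \cite{NO} proved the circular law for matrices built from iid $d\times d$ cells, where $d$ is fixed and the entries of a cell are uncorrelated but dependent. The law is also known for random Markov matrices \cite{BCC}, sign matrices with given row sums \cite{NV}, matrices with independent log-concave rows \cite{A}, and matrices with exchangeable entries \cite{ACW}. Connell and Patel \cite{CP} treat independent rows under moment and geometric hypotheses. For sparse iid entries the optimal result is due to Rudelson and Tikhomirov \cite{RT} and to Sah, Sahasrabudhe and Sawhney \cite{SSS}. Han and Song \cite{HS} recently treated independent entries with a general variance profile, under a Dini condition that excludes atoms.

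Each of these proofs needs a small ball estimate that comes from the particular model. In \cite{NO}, for instance, it comes from an inverse Littlewood--Offord theorem for multilinear forms.

\subsection{Random matrices with iid rows}
We allow arbitrary dependence inside an entire row.

\begin{definition}[Matrices with iid rows; Condition {\bf C0}]
A sequence of pairs $(\X_n,\N_n)$ of $n\times n$ complex matrices satisfies condition {\bf C0} if
\begin{enumerate}[(i)]
\item the rows of $\X_n$ are iid copies of a random vector $x=x^{(n)}$ with $\E\|x\|^2=O(1)$;
\item $\N_n$ is deterministic, $\|\N_n\|_2^2=O(n)$, and $\rank\N_n=O(n^{1-\eps})$ for some $\eps>0$.
\end{enumerate}
\end{definition}

\begin{theorem}[Universality for matrices with iid rows]\label{thm:main}
Let $(\X_n,\N_n)$ satisfy condition {\bf C0}. If $\X_n$ obeys the Marchenko--Pastur law, then $\X_n+\N_n$ obeys the circular law.
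\end{theorem}

Under the usual normalization the hypothesis is also necessary.

\begin{theorem}[Equivalence of the two laws]\label{thm:equiv}
Let the rows of $\X_n$ be iid copies of $x$, where $\E\|x\|^2\to1$. Then $\X_n$ obeys the circular law if and only if it obeys the Marchenko--Pastur law.
\end{theorem}

For isotropic rows this gives an explicit criterion.

\begin{corollary}\label{cor:iso}
Let the rows of $\X_n$ be iid copies of $x$, where $n\,\E x^*x$ is the identity, and let $x'$ be an independent copy of $x$. Then $\X_n$ obeys the circular law if and only if $\|x\|\to1$ in probability and
$$n\,\P(|\langle x,x'\rangle|>\tau)\to0\quad\text{for every }\tau>0.$$
\end{corollary}

By Theorem \ref{thm:main}, the hypothesis of Theorem \ref{thm:Y} implies the circular law as soon as $\E\|x\|^2=O(1)$. This covers, for example, the block-independent and tensor models of \cite{BVZ}. Theorem \ref{thm:main} also contains the sparse circular law of \cite{RT,SSS}. It applies even when quadratic forms do not concentrate, as for a Gaussian vector supported on a randomly chosen one of two fixed halves of the coordinates (see \cite{Y2}). Here is one more consequence; Li, Litvak and Yu \cite{LLY} obtained it for $\log^{2+\eps}n\le d=o(n)$.

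\begin{corollary}\label{cor:comb}
Let the rows of $\M_n$ be independent and uniformly distributed among the $0/1$ vectors with exactly $d$ ones. If $d\le n/2$ and $d\to\infty$, however slowly, then $\M_n/\sqrt{d(1-d/n)}$ obeys the circular law.
\end{corollary}

The rows in Theorem \ref{thm:main} cannot be merely independent, since a real diagonal matrix can obey the Marchenko--Pastur law. Our results give convergence in probability, whereas \cite{TV,NO} give almost sure convergence. Also, the rows in \cite{NO} are dependent in groups of $d$, so that ensemble is not a special case of ours.

\subsection{Least singular value bound}
One part of the proof is the following estimate. The averaging over $z$ is needed, because $\X_n$ may have deterministic eigenvalues.

\begin{theorem}[Least singular value bound]\label{thm:lsv}
Assume the hypotheses of Theorem \ref{thm:main}. Let $\rho,\alpha>0$, and let $z$ be uniform on the circle $|z|=\rho$ and independent of $\X_n$. Then
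$$\P\big(\sigma_n(\X_n+\N_n-z)\le e^{-\alpha n}\big)\to0 .$$
\end{theorem}

\subsection{Overview}
Section \ref{sec:up} shows that, for any matrix and a typical $z$, a large space of very accurate approximate eigenvectors cannot be localized. Section \ref{sec:approach} divides the control of the small singular values into two steps, which are carried out in Sections \ref{sec:step1} and \ref{sec:step2}. Theorems \ref{thm:main} and \ref{thm:lsv} are proved in Section \ref{sec:univ}. The converse and the corollaries are proved in the appendix.

Several ingredients have precedents. Writing the determinant as a product of distances goes back to \cite{TV}, and exposing the last rows gradually is the strategy of \cite{SSS}. Our a priori bound from Jensen's formula is in the spirit of Craig and Simon \cite{CS}. The telescoping in Section \ref{sec:step1} resembles the pinning lemma of \cite{Mon}. Level sets of approximate null vectors were studied, for specific models, in \cite{RV,LLTTY}. The second moment of the determinant is used to calibrate the potential in \cite{HS}, and the concavity argument in the appendix is related to one in \cite{Y2}.

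\subsection{Notation}
We drop the subscript $n$. The notations $a\ll b$, $b\gg a$ and $a=O(b)$ mean $|a|\le Cb$. In Sections \ref{sec:up}--\ref{sec:step1} the constant depends only on the bounds in the hypotheses; later it may also depend on parameters that have been fixed. We write $a_\pm=\max(\pm a,0)$.

The rows $x_i$ of $\X$ and the standard basis vectors $e_i$ are row vectors. A scalar stands for that multiple of the identity. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\A\|_1$ for the sum of the singular values, and $\tr_n=\frac1n\tr$. The submatrix with rows $I$ and columns $J$ is $\A_{I,J}$. The orthogonal projection onto a subspace $U$ is $P_U$, and $P_J$ projects onto the coordinate subspace $\C^J$. In Sections \ref{sec:up}--\ref{sec:step2}, \emph{$z$ is uniform on the unit circle and independent of all other basic random variables}, and $\P,\E$ include the average over $z$.

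\section{Approximate eigenvectors and the uncertainty principle}\label{sec:up}

The next result makes no assumption on the distribution of the matrix beyond its size.

\begin{theorem}[Uncertainty principle]\label{thm:up}
Let $\mathcal F$ be a $\sigma$-algebra independent of $z$. Let $\Y,\N$ be $\mathcal F$-measurable $n\times n$ matrices with $\E\|\Y\|_2^2+\E\|\N\|_2^2=O(n)$ and $\rank\N\le r$. Let $T\ge1$, and let $U=U(z)$ be a subspace, depending on $\mathcal F$ and $z$, such that $\|(\Y-z)u\|\le e^{-T}\|u\|$ for all $u\in U$. Put
$$t:=\frac1n\,\E\,\#\{j:\|e_j(z-\N)P_U\|>e^{-T}\}.$$
Then
$$\E\dim U\ll\frac nT\Big(\Big(t+\frac rn\Big)^{1/4}+\frac1T\Big).$$
\end{theorem}

\begin{proof}(of Theorem \ref{thm:up})
Since $\dim U\le n$, we may assume that $T$ exceeds a large constant.

\emph{Reduction to $\N=0$.} Put
$$\Y':=\begin{bmatrix}\Y-\N&\Y-\N\\ \N&\N\end{bmatrix},\qquad u':=\begin{bmatrix}(z-\N)u\\ \N u\end{bmatrix}.$$
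Then $\|u'\|\ge\|u\|/\sqrt2$ and $\|(\Y'-z)u'\|=\|(\Y-z)u\|$. In an orthonormal basis adapted to the range of $\N$, the second half of $u'$ is supported on $r$ fixed coordinates. So the theorem follows from the case $\N=0$, $r=0$, applied to $\Y'$ and $T-1$. We now assume this case, and write $J=J(z)$ for the set counted by $t$.

\emph{Truncation.} Let $\Pi$ project onto the span of the right singular vectors of $\Y$ with singular value at most $T$. Its corank is at most $\|\Y\|_2^2/T^2$. Since $\|P_{J^c}P_U\|_2^2\le ne^{-2T}$, at most $ne^{-T}$ singular values of $P_{J^c}P_U$ exceed $e^{-T/2}$. Hence $U$ has a subspace $U_1$, of expected codimension $O(n/T^2)$, on which $\Pi u=u$ and $\|P_{J^c}u\|\le e^{-T/2}\|u\|$. Replace $\Y$ by $\Y\Pi$ and $U$ by $P_JU_1$. With $\eta:=e^{-T/15}$, we may thus assume that
$$\|\Y\|\le T,\qquad U(z)\subset\C^{J(z)},\qquad\|(\Y-z)u\|\le\eta^5\|u\|\quad(u\in U(z)).$$

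\emph{Fourier transform.} Let $K$ be an integer with $K_0\le K\le T$, where $K_0$ is a large absolute constant. Put $s:=\lfloor T/K\rfloor$ and $M:=K^2s\ge KT/2$. Let $z_a:=ze^{2\pi\sqrt{-1}a/M}$ for $0\le a<M$, and let $\mathcal U:=\bigoplus_aU(z_a)$ be the external direct sum. For $u=(u_a)\in\mathcal U$ define $\hat u_l:=M^{-1/2}\sum_az_a^lu_a$. By Parseval's identity,
\begin{equation}\label{eq:pars}
\sum_{l=0}^{M-1}\|\hat u_l\|^2=\|u\|^2,\qquad\sum_{l=0}^{M-1}\|\hat u_{l+1}-\Y\hat u_l\|^2\le\eta^{10}\|u\|^2 .
\end{equation}
We use two elementary facts.

(a) If a scalar sequence $f=(f_a)$ is supported on a set of $s$ indices, then $\|f\|\le\eta^{-1}\|(\hat f_l)_{0\le l<s}\|$. Indeed, the $j$-th nearest node to $z_a$ is at distance at least $2j/M$. So each Lagrange polynomial of these $s$ nodes is bounded on the unit circle by $M^{s-1}/(s-1)!$, and so is the Euclidean norm of its coefficient vector. Pairing this vector with $(\hat f_l)_{l<s}$ gives $M^{-1/2}f_a$. The claim follows because
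$$\sqrt{sM}\,\frac{M^{s-1}}{(s-1)!}\le(2eM/s)^s\le(2eK^2)^{T/K}\le\eta^{-1}.$$

(b) For a $p\times p$ matrix $\A$, consider the map
$$\mathcal L_{\A,q}(w_0,\dots,w_{q-1}):=(w_0,\;w_1-\A w_0,\;\dots,\;w_{q-1}-\A w_{q-2}).$$
It has determinant one, so its singular values satisfy $\sum(\log\sigma_j)_-=\sum(\log\sigma_j)_+\le\sum\sigma_j\le q(p+\sqrt p\,\|\A\|_2)$. Hence $\|w\|\le\eta^{-1}\|\mathcal L_{\A,q}w\|$ on a subspace of codimension at most $15q(p+\sqrt p\,\|\A\|_2)/T$. We call this the good subspace.

\emph{Counting dimensions.} Let $J_0$ consist of the coordinates that lie in more than $s$ of the sets $J(z_a)$. Then $\E|J_0|\le K^2tn$. Impose the following linear conditions on $u\in\mathcal U$:
\begin{itemize}
\item $\hat u_0=0$;
\item $(\hat u_l)_{l<s}$ lies in the good subspace of $\mathcal L_{\Y,s}$;
\item $(P_{J_0}\hat u_l)_{l<M}$ lies in the good subspace of $\mathcal L_{\A,M}$, where $\A=\Y_{J_0,J_0}$.
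\end{itemize}
The first two conditions and \eqref{eq:pars} give $\|(\hat u_l)_{l<s}\|\le\eta^4\|u\|$. Applying (a) to each coordinate outside $J_0$, we get $\|P_{J_0^c}u\|\le\eta^3\|u\|$. The image of $(P_{J_0}\hat u_l)_{l<M}$ under $\mathcal L_{\A,M}$ therefore has norm at most $(\eta^5+T\eta^3)\|u\|\le\eta^2\|u\|$. The third condition gives $\|P_{J_0}u\|\le\eta\|u\|$, and so $u=0$.

Thus $\dim\mathcal U$ is at most the number of conditions. Taking expectations and using the Cauchy--Schwarz inequality,
$$M\,\E\dim U\ll n+\frac{sn}T+\frac MT\,nK\sqrt t,\qquad\text{so}\qquad\E\dim U\ll\frac nT\Big(\frac1K+K\sqrt t\Big).$$
Take $K=\max(K_0,\lfloor\min(T,t^{-1/4})\rfloor)$.
\end{proof}

\section{Singularity of matrices with iid rows: the approach}\label{sec:approach}

In Sections \ref{sec:approach}--\ref{sec:step2} we assume condition {\bf C0}. Put $b_i:=e_i(z-\N)$, so that the $i$-th row of $\X+\N-z$ is $x_i-b_i$.

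Let $(S,Z,I)$ be a uniformly random partition of $\{1,\dots,n\}$ with $|Z|=m$ and $|I|=c$, independent of $\X$. Let $\R=\R_{m,c}$ be the $(n-c)\times n$ matrix with the \emph{intact} rows $x_i-b_i$, $i\in S$, and the \emph{erased} rows $-b_i$, $i\in Z$. It consists of the rows outside $I$ of $\Y-z$, where
\begin{equation}\label{eq:Y}
\Y:=P_S\X+\N .
\end{equation}
Put $\vol\R:=\det(\R\R^*)^{1/2}$ and $F(m,c):=\E\log\vol\R_{m,c}$. Our aim is a lower bound for $F(0,0)=\E\log|\det(\X+\N-z)|$.

We have $\vol\R\ge|\det(z-\Y_{I^c,I^c})|$, which is the modulus of a monic polynomial in $z$. Jensen's formula and Hadamard's inequality give
\begin{equation}\label{eq:F}
0\le F(m,c)\ll n .
\end{equation}
In particular $V:=\ker\R$ has dimension $c$ almost surely. For $c\ge1$ and a uniformly random $i\in I$, define the random variables
$$\ell=\ell(m,c):=-\log\|(x_i-b_i)P_V\|,\qquad h=h(m,c):=-\log\|b_iP_V\|.$$
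By the base times height formula, their means are
\begin{equation}\label{eq:incr}
\bar\ell(m,c)=F(m,c)-F(m,c-1),\qquad\bar h(m,c)=F(m,c)-F(m+1,c-1).
\end{equation}
Appending a row shrinks $V$. So $\ell$ and $h$ increase stochastically when $(m,c)$ is replaced by $(m,c-1)$ or by $(m+1,c-1)$. We refer to this as \emph{monotonicity}. Clearly $\E\ell_-+\E h_-\ll1$. Summing \eqref{eq:incr} over $c$ steps and using monotonicity and \eqref{eq:F}, we obtain
\begin{equation}\label{eq:crude}
\E|\ell(m,c)|+\E|h(m,c)|\ll n/c .
\end{equation}

Theorem \ref{thm:up} shows that values much larger than $n/c$ contribute little. Let $\mathcal N_T(\R)$ be the number of the $n-c$ singular values of $\R$ that are at most $e^{-T}$, and put
$$\Lambda_T(\R):=\tfrac12\log\det(\R\R^*+e^{-2T})-\log\vol\R\ge0.$$
We will use the following case of the Schur complement formula: appending a row $y$ to $\R$ multiplies $\det(\R\R^*+\eta)$ by
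\begin{equation}\label{eq:schur}
\eta+y\,\mathcal P y^*,\qquad\text{where }P_V\preceq\mathcal P:=\eta(\R^*\R+\eta)^{-1}\preceq1 .
\end{equation}

\begin{lemma}[Tail bounds]\label{lem:tail}
For $T\ge4$,
\begin{align}
T\,\E\mathcal N_T(\R_{m,c})+\E\Lambda_T(\R_{m,c})&\ll n\Big(\frac n{(c+1)T}\Big)^{1/4}&&(c\ge0),\label{eq:tail1}\\
\E(\ell-T)_++\E(h-T)_+&\ll\frac nc\Big(\frac n{cT}\Big)^{1/4}&&(c\ge1).\label{eq:tail2}
\end{align}
\end{lemma}

\begin{proof}(of Lemma \ref{lem:tail})
Let $T\ge2$, and let $U\subset\C^{I^c}$ be spanned by the left singular vectors counted by $\mathcal N_T(\R)$. If $d_j$ is the distance from the $j$-th row of $\R$ to the span of the other rows, then
$$d_j^{-2}=[(\R\R^*)^{-1}]_{jj}\ge e^{2T}\|e_jP_U\|^2 .$$
Theorem \ref{thm:up}, applied with $\Y^*$, $\bar z$, $T/2$ and no perturbation, gives
\begin{equation}\label{eq:NT}
\E\mathcal N_T(\R)\ll\frac nT\Big(t^{1/4}+\frac1T\Big),\qquad t:=\frac1n\E\,\#\{j:d_j<e^{-T/2}\}.
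\end{equation}
For a random intact row, $-\log d_j$ has the law of $\ell(m,c+1)$. For a random erased row it has the law of $h(m-1,c+1)$. So $t\ll n/((c+1)T)$ by \eqref{eq:crude}, which proves the bound on $\mathcal N_T$ for all $T\ge2$. The bound on $\Lambda_T$ follows from
$$\Lambda_T=\int_{-\infty}^\infty\frac{\mathcal N_s}{1+e^{2(T-s)}}\,ds\le ne^{-T}+\int_{T/2}^\infty\mathcal N_s\,ds .$$

By \eqref{eq:schur}, appending a row $y$ increases $\Lambda_T$ by at least $(-\log\|yP_V\|-T)_+$. Append $\lceil c/2\rceil$ intact rows to $\R_{m,c}$, one at a time. Monotonicity gives $\lceil c/2\rceil\,\E(\ell-T)_+\le\E\Lambda_T(\R_{m,\lfloor c/2\rfloor})$. The same argument with erased rows applies to $h$.
\end{proof}

The bound \eqref{eq:crude} is not enough, because we need the last $\delta n$ rows together to cost only a small multiple of $n$. We proceed in two steps. The first deals with all but a bounded number of rows and needs nothing beyond {\bf C0}.

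\begin{theorem}[Step 1]\label{thm:step1}
For every $\tau>0$ there are $c_0,\delta>0$ with the following property. For all large $n$ there are integers $c'\le c_0$, $m\le\tau n$ and $\delta n\le c\le\tau n$ such that
$$F(0,c')\ge F(m,c)-\tau n .$$
\end{theorem}

The second step deals with the last rows. It uses a qualitative condition that we will deduce from the Marchenko--Pastur law.

\begin{definition}[Condition {\bf C1}]
The sequence $\X_n$ satisfies condition {\bf C1} if for every $\beta>0$ there is $\gamma>0$ such that, with probability $1-o(1)$,
\begin{enumerate}[(i)]
\item at most $\beta n$ singular values of $\X$ are less than $\gamma$;
\item for every set $I$ with $\beta n\le|I|\le(1-\beta)n$, at least $\gamma n$ singular values of $\X_{I,I^c}$ are at least $\gamma$.
\end{enumerate}
\end{definition}

\begin{theorem}[Step 2]\label{thm:step2}
Under conditions {\bf C0} and {\bf C1}, $\E\,\ell(0,1)_+=o(n)$.
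\end{theorem}

\section{Singularity of matrices with iid rows: proof of Theorem \ref{thm:step1}}\label{sec:step1}

We will show that restoring an erased row essentially never decreases $F$, and that it increases $F$ substantially unless $\bar h$ is much smaller than $n/c$. By \eqref{eq:F} such increases cannot go on for long. So erasing a suitable number of rows improves \eqref{eq:crude} by a power.

\subsection{One scale}
Fix an integer $k$ and a real number $K$, larger than a suitable constant, with
$$K^{400}\le\min(k,\,n/k,\,n^\eps).$$
Put
$$w:=n/k,\qquad W:=K^{31}k,\qquad L:=w/K .$$
In this subsection $0\le m\le2W$ and $k<c\le2k$. Define
$$\Delta=\Delta(m,c):=\big[\bar h(m+1,c-1)-\bar h(m,c)\big]+\big[\bar h(m,c-1)-\bar h(m,c)\big].$$
Both brackets are nonnegative, by monotonicity. We first show that $x_i$ rarely cancels $b_i$ on $V$.

\begin{lemma}\label{lem:coll}
For $G\ge4$ we have $\P(\ell-h>G)^2\le1/k+2\Delta/G$.
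\end{lemma}

\begin{proof}(of Lemma \ref{lem:coll})
Let $x$ be a fresh copy of a row. Say that $i\in I$ \emph{collides} if $\|(x-b_i)P_V\|<e^{-G}\|b_iP_V\|$, and let $q$ be the proportion of such $i$. Since the rows are iid, $\E q=\P(\ell-h>G)$. Two distinct random indices $i,i'\in I$ both collide with probability at least $\E q^2-1/k$. In that case $\|b_iP_V\|\le2\|b_{i'}P_V\|$, and hence
$$\|(b_i-b_{i'})P_V\|\le3e^{-G}\|b_{i'}P_V\|.$$
Moving $i$ from $I$ to $Z$ then increases $-\log\|b_{i'}P_V\|$ by at least $G-\log3\ge G/2$. This increase is always nonnegative, and its mean is at most $\Delta$. The lemma follows from Markov's inequality.
\end{proof}

Next we show that if $b_i$ is often tiny on $V$, then $x_i$ has a fair chance of being much larger.

\begin{lemma}\label{lem:gain}
There is a constant $C_1$ such that, if $\bar h(m,c)\ge C_1L$, then
$$\P\big(h\ge2L,\ \|x_iP_V\|>e^{-L}\big)+\Delta/L\gg K^{-29}.$$
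\end{lemma}

\begin{proof}(of Lemma \ref{lem:gain})
By \eqref{eq:tail2} with $T=K^4w$, we have $\bar h\le3L+K^4w\,\P(h\ge3L)+O(L)$. So $\P(h\ge3L)\ge K^{-5}$ if $C_1$ is large.

Choose distinct $i,j\in I$ at random, and move $j$ to $S$. Call the new partition $(S',Z,I')$ and the new kernel $V'\subset V$, and let $\Y'$ be the corresponding matrix \eqref{eq:Y}. Put
\begin{gather*}
I_0:=\{p\in I':\|b_pP_{V'}\|\le e^{-3L}\},\qquad\alpha:=|I_0|/|I'|,\\
\theta:=\tfrac1n\,\#\{p\in S':\|b_pP_{V'}\|>e^{-L}\}.
\end{gather*}
Then $\E\alpha\ge K^{-5}$. Hence the event $\mathcal E:=\{\alpha\ge K^{-5}/2\}$ satisfies $\E\alpha\one_{\mathcal E}\ge K^{-5}/2$.

The space $U_0:=\{v\in V':b_pv=0\text{ for all }p\in I'\setminus I_0\}$ has dimension at least $|I_0|$, and $\|(\Y'-z)P_{U_0}\|_2^2\le|I_0|e^{-6L}$. So it has a subspace $U$, of dimension at least $|I_0|/2$, on which $\|(\Y'-z)u\|\le e^{-L}\|u\|$. Outside $\mathcal E$ we redefine $U:=\{0\}$. Only indices $p\in S'$ can satisfy $\|b_pP_U\|>e^{-L}$, and at most $\theta n\one_{\mathcal E}$ of them do. Since $n/L=kK$, Theorem \ref{thm:up} gives
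$$\tfrac14kK^{-5}\le\E\dim U\ll kK\Big(\big(\E\theta\one_{\mathcal E}+K^{-400}\big)^{1/4}+K^{-399}\Big).$$
Thus $\E\theta\one_{\mathcal E}\gg K^{-24}$, and so $\E\alpha\theta\gg K^{-29}$.

Given $\X$, $z$ and the new partition, the indices $i$ and $j$ are independent and uniform in $I'$ and $S'$. So with probability at least $\E\alpha\theta$ we have $i\in I_0$ and
$$\|x_jP_V\|\ge\|x_jP_{V'}\|=\|b_jP_{V'}\|>e^{-L}.$$
By Markov's inequality, $\|b_iP_V\|\le e^L\|b_iP_{V'}\|$ outside an event of probability at most $\Delta/L$. Finally, $(V,b_i,x_j)$ has the same law as $(V,b_i,x_i)$.
\end{proof}

\begin{lemma}\label{lem:scale}
There are integers $c_*\in[k,2k)$ and $m_*\in[W,3W/2]$ such that
\begin{enumerate}[(i)]
\item $F(m,c_*)\ge F(m',c_*)-O(n/K)$ whenever $0\le m\le m'\le2W$;
\item $\bar h(m_*,c_*+1)\le C_1w/K$.
\end{enumerate}
\end{lemma}

\begin{proof}(of Lemma \ref{lem:scale})
Sum $\Delta(m,c)$ over the whole range of $(m,c)$. The first bracket telescopes along the lines on which $m+c$ is constant, and the second along those on which $m$ is constant. There are $O(W)$ lines, and each contributes $O(w)$ by \eqref{eq:crude}. We may therefore fix $c\in(k,2k]$ such that
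\begin{equation}\label{eq:Delta}
\sum_{m\le2W}\Delta(m,c)\ll Ww/k .
\end{equation}
Put $c_*:=c-1$, $G:=K^{-32}w$ and $T:=K^{128}w$. On the event $\mathcal G$ of Lemma \ref{lem:gain} we have $\ell\le L+1$, so $\ell-h\le-L/2$. Hence, pointwise,
$$\ell-h\le G+T\one_{\{\ell-h>G\}}+(\ell-T)_++h_--\tfrac L2\one_{\mathcal G}.$$
Take expectations and use \eqref{eq:incr}, \eqref{eq:tail2} and the last two lemmas. For some constant $a>0$ we get
\begin{equation}\label{eq:exch}
F(m+1,c_*)-F(m,c_*)\le\mathrm{err}(m)-aK^{-30}w\,\one_{\{\bar h(m,c)\ge C_1L\}},
\end{equation}
where
$$0\le\mathrm{err}(m)\ll K^{-32}w+K^{128}w\,\big(1/k+\Delta/G\big)^{1/2}+\Delta .$$
By \eqref{eq:Delta} and the Cauchy--Schwarz inequality,
$$\sum_{m\le2W}\mathrm{err}(m)\ll Ww\big(K^{-32}+K^{144}k^{-1/2}\big)\ll n/K,$$
because $Ww=K^{31}n$ and $k\ge K^{400}$. Summing \eqref{eq:exch} proves (i). Suppose that (ii) failed for every integer in $[W,3W/2]$. The sum of \eqref{eq:exch} over these integers would be at most $O(n/K)-aKn/4$. For large $K$ this contradicts \eqref{eq:F}.
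\end{proof}

\subsection{Proof of Theorem \ref{thm:step1}}
Let $j_0$ be a large constant and $\delta$ a small one, and define $j_1$ by $\delta n\le2^{j_1}<2\delta n$. For $j_0\le j\le j_1$ apply Lemma \ref{lem:scale} with
$$k_j:=2^j,\qquad K_j:=\min(k_j,\,n/k_j,\,n^\eps)^{1/400},$$
and call the resulting numbers $W_j,c_j,m_j$. Note that $W_{j+1}\ge3W_j/2$.

Let $r:=c_{j+1}-c_j$, so that $1\le r\le4k_j$. By \eqref{eq:incr}, monotonicity and part (ii) of the lemma,
\begin{align*}
F(m_j+1,c_j)&=F(m_j+1-r,c_{j+1})-\sum_{l=0}^{r-1}\bar h(m_j-l,\,c_j+1+l)\\
&\ge F(m_j+1-r,c_{j+1})-O(n/K_j).
\end{align*}
Since $0\le m_j+1-r\le m_{j+1}+1\le2W_{j+1}$, part (i) gives
$$F(m_j+1,c_j)\ge F(m_{j+1}+1,c_{j+1})-O(n/K_j).$$
Part (i) also gives $F(0,c_{j_0})\ge F(m_{j_0}+1,c_{j_0})-O(n/K_{j_0})$. The errors add up to
$$O\Big(n\sum_jK_j^{-1}\Big)\ll n\big(2^{-j_0/400}+\delta^{1/400}+n^{-\eps/400}\log n\big).$$
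Moreover $c_{j_0}<2^{j_0+1}$, $\delta n\le c_{j_1}\le4\delta n$ and $m_{j_1}+1\le2(2\delta)^{369/400}n$. It remains to take $j_0$ large and $\delta$ small in terms of $\tau$. \qed

\section{Singularity of matrices with iid rows: proof of Theorem \ref{thm:step2}}\label{sec:step2}

Put $\M:=\X+\N-z$. For $\xi\in\C^n$ define the set of \emph{clustered} coordinates by
$$\mathcal A_\xi(d,\omega):=\big\{i:\ \#\{j:|\xi_i-\xi_j|\le e^{-dn}\}\ge\omega n\big\}.$$
Let $v$ be an approximate null vector of $\M$. We show that if $xv$ concentrates near a point, then almost all coordinates of $(z-\N)v$ are clustered. We then use Theorem \ref{thm:up} to exclude this for most $z$.

\subsection{Concentration forces clustering}
Let $\X'$ be an independent copy of $\X$, with rows $x'_j$.

\begin{lemma}\label{lem:cluster}
Assume {\bf C0} and {\bf C1}. For all $\alpha,\beta\in(0,1)$ there is $\omega>0$ such that the following holds with probability at least $1-\beta-o(1)$. Let $v$ be any unit vector with $\|\M v\|\le e^{-\alpha n}$, and suppose that at least $\beta n$ of the numbers $x'_jv$ lie in one disk of radius $e^{-\alpha n}$. Then $\xi:=(z-\N)v$ satisfies $|\mathcal A_\xi(\alpha/2,\omega)|\ge(1-\beta)n$.
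\end{lemma}

\begin{proof}(of Lemma \ref{lem:cluster})
By {\bf C1} there is $\gamma\in(0,\beta/8]$ such that, with probability $1-o(1)$:
\begin{itemize}
\item $\|\X\|$, $\|\X'\|$ and $\|\N\|$ are at most $n$;
\item at most $\beta n/4$ singular values of $\X'$ are less than $\gamma$;
\item if $\beta n/4\le|I|\le(1-\beta)n$, then at least $4\gamma n$ singular values of $\X_{I,I^c}$ are at least $\gamma$.
\end{itemize}
Put $l_0:=\lceil1/\gamma\rceil$, $\kappa:=\alpha/(2l_0)$ and $d_l:=\alpha-l\kappa$. By \eqref{eq:tail1} there is a constant integer $r$ such that, with probability at least $1-\beta$, at most $r$ singular values of $\M$ are at most $e^{-\kappa n/3}$. We work on the intersection of these events. Constants $1=\omega_0>\omega_1>\dots>\omega_{l_0}=\omega$ will be chosen at the end.

Suppose that $v$ violates the conclusion. The sets $\mathcal A_l:=\mathcal A_\xi(d_l,\omega_l)$ increase with $l$, so $|\mathcal A_{l+1}\setminus\mathcal A_l|\le\gamma n$ for some $l<l_0$. Put $I:=\mathcal A_l$. Then $|I|<(1-\beta)n$.

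\emph{Confining $v$.} We claim that $v$ is within $n^{O(1)}e^{-d_ln}$ of a subspace $H$ with
\begin{equation}\label{eq:dimH}
\dim H\le|I^c|-3\gamma n,
\end{equation}
and that $H$ belongs to a list of at most $(2/\omega_l)^n$ subspaces determined by $z$, $\X'$, $l$, $I$ and the rows $x_i$, $i\in I$.

Suppose first that $|I|<\beta n/4$. Let $J$ be the set of indices $j$ for which $x'_jv$ lies in the disk. Let $\A$ be the matrix obtained from the rows $x'_j$, $j\in J$, by subtracting their average. Then $\|\A v\|\le\sqrt n\,e^{-\alpha n}$. By interlacing, at least $3\beta n/4-1$ singular values of $\A$ are at least $\gamma$. Let $H$ be the orthogonal complement of the corresponding right singular vectors. It satisfies \eqref{eq:dimH}, and there are at most $2^n$ choices of $J$.

Now suppose that $|I|\ge\beta n/4$. Take a maximal family of values $\xi_i$, $i\in I$, at mutual distances greater than $2e^{-d_ln}$. It has at most $1/\omega_l$ members. So $I$ splits into at most $1/\omega_l$ classes, on each of which $\xi$ is within $2e^{-d_ln}$ of a constant. There are at most $\omega_l^{-n}$ such partitions. Let $H_0$ be the span of $\C^{I^c}$, the indicator vectors of the classes, and the range of $\N$. Since $zv=\xi+\N v$, the vector $v$ is within $2\sqrt n\,e^{-d_ln}$ of $H_0$. The restriction of $P_I\M$ to $H_0\supset\C^{I^c}$ has at least $4\gamma n-\rank\N$ singular values that are at least $\gamma$. Let $H$ be the orthogonal complement in $H_0$ of the corresponding right singular vectors. As $\dim H_0\le|I^c|+o(n)$, the claim follows.

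\emph{Redundant rows.} Restrict the rows of $\M$ indexed by $I^c$ to $H$. Among them choose a basis of their span that has maximal volume. By Cramer's rule, each of the others is a combination of the basis with coefficients of modulus at most one. By \eqref{eq:dimH} there is a set $D$ of $\lceil\gamma n\rceil$ indices that lie neither in the basis nor in $\mathcal A_{l+1}$.

Let $\widetilde\M$ consist of the rows of $\M$ outside $D$ together with the rows of $P_{H^\perp}$. Then $\|\M u\|\le n^{O(1)}\|\widetilde\M u\|$ for all $u$. So at most $r$ singular values of $\widetilde\M$ are at most $e^{-\kappa n/2}$. Also $\|\widetilde\M v\|\le n^{O(1)}e^{-d_ln}$.

Consider the span of the $r$ lowest right singular vectors of $\widetilde\M$, and take an $e^{-n}$-net of its unit ball with at most $e^{3rn}$ points, chosen as a function of $\widetilde\M$. Some point $u$ of the net satisfies $\|u-v\|\le n^{O(1)}e^{-(d_{l+1}+\kappa/2)n}$. Put $\eta:=e^{-(d_{l+1}+\kappa/4)n}$. For large $n$,
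\begin{enumerate}[(a)]
\item $|x_iu-b_iu|\le\eta$ for all $i\in D$;
\item each disk of radius $\eta$ contains $b_iu$ for at most $\omega_{l+1}n$ indices $i\in D$.
\end{enumerate}
Here (b) holds because $|b_iu-\xi_i|\le\eta$ and $D\cap\mathcal A_{l+1}=\emptyset$.

\emph{Union bound.} Fix $l$, $I$, $D$ and the position of $H$ in its list. Condition on $z$, $\X'$ and the rows outside $D$. This determines $\widetilde\M$ and the net. For a point $u$ of the net that satisfies (b), the fact that the rows have a common law gives
$$\sum_{i\in D}\P(|x_iu-b_iu|\le\eta)=\E\,\#\{i\in D:|xu-b_iu|\le\eta\}\le\omega_{l+1}n .$$
By independence and the inequality of arithmetic and geometric means, (a) has probability at most $(\omega_{l+1}/\gamma)^{\gamma n}$, provided $\omega_{l+1}\le\gamma$. The total probability is therefore at most
$$\sum_{l<l_0}4^n\,(2/\omega_l)^n\,e^{3rn}\,(\omega_{l+1}/\gamma)^{\gamma n}.$$
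This is $o(1)$ if each $\omega_{l+1}$ is small enough in terms of $\omega_l$, $\gamma$ and $r$.
\end{proof}

\subsection{Clustering is rare}

\begin{lemma}\label{lem:rare}
Let $w(z)$ be a nonzero vector of polynomials of degree less than $n$, whose coefficients, jointly with $\X$, are independent of $z$. Put $v:=w/\|w\|$ and $\xi:=(z-\N)v$. For fixed $\alpha,\beta,\omega\in(0,1)$, the event
$$\mathcal E:=\big\{\|\M v\|\le e^{-\alpha n},\ |\mathcal A_\xi(\alpha/2,\omega)|\ge(1-\beta)n\big\}$$
has probability at most $C\alpha^{-1}\beta^{1/8}+o(1)$, where $C$ does not depend on $\alpha,\beta,\omega$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:rare})
Condition on everything except $z$. We construct an orthonormal basis, independent of $z$, in which $\xi$ is localized on $\mathcal E$.

Choose an integer $q$ with $(1-\omega)^q\le\beta$. Given indices $j_1,\dots,j_q$, call $i$ \emph{anchored} if $|\xi_i-\xi_{j_s}|\le e^{-\alpha n/2}$ for some $s$. By considering independent uniform indices, we see that they can be fixed so that
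$$\E_z\big[\one_{\mathcal E}\,\#\{i\text{ not anchored}\}\big]\le2\beta n .$$
Put $f_{is}(z):=\max\big(\frac1n\log|\xi_i-\xi_{j_s}|,-1\big)$. For large $n$ these functions take values in $[-1,1]$.

They all lie in one totally bounded subset of $L^1$ of the circle, which does not depend on $n$. Indeed, if $p\ne0$ is a polynomial of degree at most $2n$, then the $k$-th Fourier coefficient of $\frac1n\log|p|$ has modulus at most $1/|k|$ for $k\neq0$, as one sees by factoring $p$. So a rotation by an angle $\theta$ changes this function by $O(|\theta|^{1/2})$ in $L^2$. On the circle, both $(b_i-b_{j_s})w$ and $z^n\|w\|^2$ are polynomials of degree at most $2n$. Truncation does not increase differences, and $f_{is}$ is constant if the first polynomial vanishes. The Kolmogorov--Riesz criterion now applies.

We can thus partition the indices into $O(1)$ classes so that $\sum_s\E_z|f_{is}-f_{i's}|\le\alpha\beta/4$ whenever $i,i'$ are in the same class. Split the classes into groups of size $g:=\lceil\beta^{-1/2}\rceil$, leaving $O(1)$ indices over, and choose a leader in each group. Call a group \emph{good} at $z$ if its leader $i$ is anchored and $\sum_s|f_{is}(z)-f_{i's}(z)|\le\alpha/4$ for all its members $i'$. On a good group, $\xi$ is within $e^{-\alpha n/4}$ of a constant. By Markov's inequality,
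$$\E_z\big[\one_{\mathcal E}\,\#\{\text{groups that are not good}\}\big]\le3\beta n .$$

Choose an orthonormal basis of $\C^n$ that contains, for each group, $g-1$ vectors supported on that group and orthogonal to its indicator. Let $T:=\alpha n/5$. Let $U:=\C v$ on $\mathcal E$ and $U:=\{0\}$ otherwise. Remove the conditioning, and apply Theorem \ref{thm:up} to $\X+\N$ and $\N$, written in this basis. We have $t\le1/g+3g\beta+o(1)\le7\sqrt\beta+o(1)$, and $\E\dim U=\P(\mathcal E)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:step2}}
Here $I=\{i\}$ for a random index $i$. Let $w$ be the $i$-th column of the adjugate of $\M$. Its $i$-th entry is monic up to sign, so $w\ne0$. The vector $v=w/\|w\|$ spans $V$ and does not depend on $x_i$, and
$$e^{-\ell}=|x_iv-b_iv|=\|\M v\|.$$
Fix $\alpha,\beta\in(0,1)$. Let $p$ be the conditional probability of $\{\ell\ge\alpha n\}$ given $i$, $z$ and the other rows. If $p\ge2\beta$, then with conditional probability $1-o(1)$ at least $\beta n$ of the numbers $x'_jv$ are within $e^{-\alpha n}$ of $b_iv$. Lemmas \ref{lem:cluster} and \ref{lem:rare} give
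$$\P(\ell\ge\alpha n)\le2\beta+\beta+C\alpha^{-1}\beta^{1/8}+o(1).$$
Letting $\beta\to0$, we see that $\ell_+/n\to0$ in probability. By \eqref{eq:tail2} these variables are uniformly integrable. \qed

\section{Universality of random matrices with iid rows: proof of Theorem \ref{thm:main}}\label{sec:univ}

In this section we assume the hypotheses of Theorem \ref{thm:main}. The letter $\Y$ now denotes a truncation of $\X$.

\subsection{Truncation}

\begin{lemma}\label{lem:trunc}
There is a function $y=y(x)$ with the following properties, where $y'$ is an independent copy of $y$ and $\Y$ is the matrix with rows $y_i=y(x_i)$.
\begin{enumerate}[(i)]
\item $\|y\|\le1$, $\ n\,\E y^*y\preceq1$, and $\E\|y\|^2\to1$.
\item $n\,\E|\langle y,y'\rangle|^4\to0$.
\item $\E\|\X-\Y\|_1=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}(of Lemma \ref{lem:trunc})
For $A\ge1$ let $\Pi$ be the spectral projection of $n\,\E x^*x$ for the interval $[0,A]$. Put $\tilde x:=x\Pi\one_{\{\|x\|^2\le A\}}$. Let $\tilde\X$ be the corresponding matrix and $\tilde\BS:=\tilde\X^*\tilde\X$. Then
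$$\E\rank(\X-\tilde\X)\ll n/A,\qquad\sigma_j(\tilde\X)\le\sigma_j(\X).$$
The matrix Chernoff inequality \cite{Tr} states that $\E\tr\exp(\sum\A_j)\le\tr\exp((e-1)\sum\E\A_j)$ for independent matrices $0\preceq\A_j\preceq1$. It gives $\E\tr_n\exp(\tilde\BS/A)\le e^{e-1}$. So for fixed $A$, along any subsequence on which $\E\mu_{\tilde\BS}$ converges, its moments converge too. The limit is supported in $[0,4]$ and is within Kolmogorov distance $O(1/A)$ of $\mu_\MP$. Letting $A\to\infty$ slowly enough with $n$, we obtain
$$\E\tr_n\tilde\BS\to1,\qquad\E\tr_n\tilde\BS^2\to2,\qquad\E\tr_n\tilde\BS^4\to14 .$$
The Cauchy--Schwarz inequality gives $\E\|\X-\tilde\X\|_1=o(n)$.

Put $\Sigma:=\E\tilde\BS$. The first two limits say that $\E\|\tilde x\|^2=\tr_n\Sigma\to1$ and $\E\|\tilde x\|^4+(1-\frac1n)\tr_n\Sigma^2\to2$. Hence $\E(\|\tilde x\|^2-1)^2\to0$ and $\tr_n(\Sigma-1)^2\to0$. Using the functional calculus, define
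$$y:=\frac{\tilde x\,\max(\Sigma,1)^{-1/2}}{\max(\|\tilde x\|,1)} .$$
Then $\E\|y-\tilde x\|^2\to0$, and (i) and (iii) follow. By (i) and the singular value decomposition, every deterministic matrix $\A$ satisfies
\begin{equation}\label{eq:quad}
\E|y\A y^*|\le\|\A\|_1/n .
\end{equation}

Since $\sigma_j(\Y)\le\sigma_j(\tilde\X)$, we have $\E\tr_n(\sum_iy_i^*y_i)^4\le14+o(1)$. Expand the fourth power according to which of the four indices coincide. The one crossing partition contributes $(n-1)\E|\langle y,y'\rangle|^4$. To prove (ii) it suffices to show that each of the fourteen non-crossing partitions contributes $1+o(1)$.

Call $\A$ a \emph{near-identity} if $\|\A\|\le1$ and $\|\A-1\|_1=o(n)$. A product of near-identities is a near-identity. A non-crossing partition has a block that is an interval. Integrating out that block produces the matrix $n\,\E[\phi\,y^*y]$, where $\phi$ is a product of at most three factors $y\A y^*$ with near-identities $\A$. By (i) and \eqref{eq:quad}, $|\phi|\le1$ and $\E|\phi-1|\to0$. So the new matrix is again a near-identity, and we continue until no block is left.
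\end{proof}

Let $\mathcal M:=\E(y^*y)^{\otimes2}$, so that $\|\mathcal M\|_2^2=\E|\langle y,y'\rangle|^4=o(1/n)$. We have $\E|y\A y'^*|^4=\tr(\mathcal M\A^{\otimes2}\mathcal M\A^{*\otimes2})$, and $\E\sum_j|y(j)|^4$ is a sum of $n$ diagonal entries of $\mathcal M$, where $y(j)$ is the $j$-th coordinate. Hence (ii) implies
\begin{equation}\label{eq:four}
\sup_{\|\A\|\le1}n\,\E|y\A y'^*|^4\to0,\qquad\E\sum_j|y(j)|^4\to0 .
\end{equation}

\subsection{Submatrices}

\begin{lemma}\label{lem:C1}
The matrices $\X$ satisfy condition {\bf C1}.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:C1})
Part (i) holds because $\mu_\MP$ has no atom at zero. For part (ii), put $\theta:=\beta/64$. We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:cut}
\|\Y_{I,I^c}\|_2^2\ge\theta n\quad\text{whenever }\beta n\le|I|\le(1-\beta)n .
\end{equation}
This suffices. Indeed, $\Y$ obeys the Marchenko--Pastur law and $\E\tr_n(\Y^*\Y)^4=O(1)$, so $\sum_j\sigma_j(\Y)^4\le3n$ with probability $1-o(1)$. By the Cauchy--Schwarz inequality, at least $\theta^2n/12$ singular values of each $\Y_{I,I^c}$ are then at least $\sqrt{\theta/2}$. Weyl's inequalities and Lemma \ref{lem:trunc}(iii) transfer this to $\X$, with smaller constants.

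Let $\Q:=(|y_i(j)|^2)_{i,j}$. By \eqref{eq:four}, $\E\|\Q\|_2^2=o(n)$, and this also bounds the sum of the variances of the column sums of $\Q$. So by Lemma \ref{lem:trunc}(i), with probability $1-o(1)$ we have $\|\Q\|_2^2=o(n)$, and the row and column sums of $\Q$ differ from $1$ by $o(n)$ in total. Suppose that \eqref{eq:cut} fails for $I$. Comparing row and column sums gives $\|\Y_{I^c,I}\|_2^2\le\theta n+o(n)$. So both $\Q\one_I$ and $\Q^{\mathrm T}\one_I$ are within $\ell^1$ distance $3\theta n$ of $\one_I$.

The rows are exchangeable, so we may write $\Q=\pi\Q_0$, where $\pi$ is a uniformly random permutation matrix independent of $\Q_0$. Condition on $\Q_0$. The images of $\{0,1\}^n$ under $\Q_0$ and $\Q_0^{\mathrm T}$ have Gaussian width at most $\sqrt n\,\|\Q_0\|_2=o(n)$. By Sudakov's inequality they are covered by $e^{o(n)}$ Euclidean balls of radius $\theta\sqrt n$. Round the centres to the nearest $0/1$ vectors, and let $\mathcal C$ be the resulting family of sets.

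If \eqref{eq:cut} fails for $I$, then each of $I$ and $\pi^{-1}I$ is within Hamming distance $8\theta n$ of a member of $\mathcal C$. So there are $J,J'\in\mathcal C$ with
$$\min(|J|,n-|J|)\ge\beta n/2,\qquad|J\triangle\pi J'|\le\beta n/4.$$
For a fixed pair satisfying the first inequality, $\E|J\triangle\pi J'|\ge\beta n/2$. By Hoeffding's inequality for the hypergeometric distribution, the second inequality has probability at most $e^{-an}$ for some $a=a(\beta)>0$. A union bound proves \eqref{eq:cut}.
\end{proof}

\begin{proof}(of Theorem \ref{thm:lsv})
Conditions {\bf C0} and {\bf C1} are preserved when $\X$ and $\N$ are divided by $\rho$. Apply \eqref{eq:NT} to the rescaled pair with $m=c=0$ and $T=\alpha n/2$. By Theorem \ref{thm:step2}, $t=\P(\ell(0,1)>T/2)\to0$. Hence $\E\mathcal N_T\to0$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $\Y$ have iid rows that satisfy (i) and (ii) of Lemma \ref{lem:trunc}. Let $S$ be an independent, uniformly random set of size $p\gg n$. Then $\sqrt{n/p}\;\Y_{S,S}$ obeys the Marchenko--Pastur law.
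\end{lemma}

\begin{proof}(of Lemma \ref{lem:sub})
Let $u$ be the restriction of $\sqrt{n/p}\,y$ to $S$. Given $y$, the variable $\|u\|^2$ has mean $\|y\|^2$ and variance $O(\sum_j|y(j)|^4)$. So we may fix $S$, outside a set of probability $o(1)$, such that $\E|\,\|u\|^2-1|\to0$. We also have $\|u\|=O(1)$ and $p\,\E u^*u\preceq1$. Hence $\|p\,\E u^*u-1\|_1=o(p)$.

Let $u_1,\dots,u_p$ be the rows and put $\G:=(\sum_ju_j^*u_j+\eta)^{-1}$ for a fixed $\eta>0$. Subscripts on $\G$ indicate omitted rows. Put $\bar\G:=\E\G_1$ and $a:=u_1\G_1u_1^*$. Omitting row $j$ changes $a$ by at most $|u_1\G_{1j}u_j^*|^2$. The Efron--Stein inequality, applied conditionally on $u_1$, and \eqref{eq:four} give $\E|a-u_1\bar\G u_1^*|^2\to0$.

Let $g>0$ solve $\eta g(1+g)=1$; this is the Stieltjes transform of $\mu_\MP$ at $-\eta$. Put $\mathcal D:=\|\bar\G-g\|_1/p$. As in \eqref{eq:quad}, $\E|a-g|\le\mathcal D+o(1)$. In the matrix identity
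\begin{equation}\label{eq:res}
1=\eta\,\E\G+p\,\E\frac{u_1^*u_1\G_1}{1+a}
\end{equation}
replace $a$ by $g$, and use $\eta+1/(1+g)=1/g$. We obtain $\mathcal D/g\le C\eta^{-1}\mathcal D+o(1)$, with $C$ independent of $\eta$. As $g\le1/\eta$, it follows that $\mathcal D\to0$ for all large $\eta$. So the mean ESD converges to $\mu_\MP$. Changing one row changes the distribution function of the ESD by at most $1/p$, and the bounded differences inequality gives convergence in probability.
\end{proof}

\subsection{The logarithmic potential}
Put
$$U_n(z):=\frac1n\log|\det(\X+\N-z)|,\qquad
U(z):=\begin{cases}(|z|^2-1)/2,&|z|\le1,\\ \log|z|,&|z|>1.\end{cases}$$
These are the potentials of $\mu_{\X+\N}$ and $\mu_\cir$. For $\eta>0$ let $\Phi_\eta(\R):=\frac1{2n}\log\det(\R\R^*+\eta)$. Mirsky's inequality $\sum_j|\sigma_j(\R)-\sigma_j(\R')|\le\|\R-\R'\|_1$ gives
\begin{equation}\label{eq:lip}
|\Phi_\eta(\R)-\Phi_\eta(\R')|\le\frac{\|\R-\R'\|_1}{n\sqrt\eta}.
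\end{equation}
Since $\|\N\|_1=o(n)$, we may replace $\X$ by $\Y$ and $\N$ by $0$ inside $\Phi_\eta$, at a cost of $o(1)$ in $L^1$.

\begin{lemma}[Upper bound]\label{lem:upper}
For every fixed $z\in\C$, $\E(U_n(z)-U(z))_+\to0$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:upper})
Write $\mathsf e_k(\A)$ for the sum of the $k\times k$ principal minors of $\A$. Fix $\tau>0$, and let $\G$ be an independent matrix with iid centered complex Gaussian entries of variance $\tau/n$. For any matrix $\A$,
$$\E|\det(\A+\G)|^2=\sum_kk!\,(\tau/n)^k\,\mathsf e_{n-k}(\A\A^*)\ge e^{-\tau n}\det(\A\A^*+\tau^2),$$
because $k!\ge(\tau n)^ke^{-\tau n}$.

The matrix $\mathbf Z:=\Y+\G$ has iid rows, and their second moment matrix $\Sigma$ has trace at most $1+\tau$. Expand $\det(\mathbf Z-z)=\sum_S(-z)^{n-|S|}\det\mathbf Z_{S,S}$. The terms indexed by $S$ and $S'$ are orthogonal if $|S\setminus S'|\ge2$, since integrating out two rows in $S\setminus S'$ produces two equal rows. So each term is orthogonal to all but $(n+1)^2$ terms. Moreover $\E|\det\mathbf Z_{S,S}|^2=|S|!\det\Sigma_{S,S}$, and Maclaurin's inequality gives $\mathsf e_k(\Sigma)\le\binom nk((1+\tau)/n)^k$. Hence
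$$\E|\det(\mathbf Z-z)|^2\le(n+1)^2(1+\tau)^n\,\frac{n!}{n^n}\sum_{l=0}^n\frac{(n|z|^2)^l}{l!}\le n^{O(1)}e^{\tau n+2nU(z)}.$$
Together these bounds give $\E\exp(2n\Phi_{\tau^2}(\Y-z))\le n^{O(1)}e^{2n(U(z)+\tau)}$. Therefore $\E(\Phi_{\tau^2}(\Y-z)-U(z)-\tau)_+\to0$. Since $U_n(z)\le\Phi_{\tau^2}(\X+\N-z)$ and $\tau$ is arbitrary, the lemma follows from \eqref{eq:lip}.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
Let $\rho>0$, and let $z$ be uniform on the unit circle. Then $\liminf_n\E\,U_n(\rho z)\ge U(\rho)$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:lower})
Jensen's formula gives $\E\,U_n(\rho z)\ge\log\rho$, so we may assume $\rho<1$. We use the notation of Section \ref{sec:approach} for the pair $(\X/\rho,\N/\rho)$, so that $\E\,U_n(\rho z)=\log\rho+F(0,0)/n$.

Fix a small $\tau>0$ and take $c',m,c$ from Theorem \ref{thm:step1}. By monotonicity, Lemma \ref{lem:C1} and Theorem \ref{thm:step2},
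$$F(0,0)\ge F(0,c')-c_0\,\E\,\ell(0,1)_+\ge F(m,c)-\tau n-o(n).$$
Since $c\ge\delta n$, \eqref{eq:tail1} provides a constant $\eta>0$ such that $F(m,c)/n\ge\E\Phi_\eta(\R_{m,c})-\tau$. Let $\R$ be the matrix with rows $y_i/\rho-ze_i$ for $i\in S$ and $-ze_i$ for $i\in Z$. By \eqref{eq:lip},
\begin{equation}\label{eq:low}
F(0,0)/n\ge\E\Phi_\eta(\R)-2\tau-o(1).
\end{equation}

Put $t:=1-\rho^2$. One at a time and independently, replace each row $i\in S$ of $\R$ by $y_i/(\rho\sqrt t)$ with probability $t$, and by $e_i/\rho$ with probability $\rho^2$. Consider one step, and let $\mathcal P$ be the matrix in \eqref{eq:schur} built from the other rows. Put $a:=y_i\mathcal Py_i^*/\rho^2$ and $b:=e_i\mathcal Pe_i^*$. As $\mathcal P$ is independent of $y_i$, we have $\E|y_i\mathcal Pe_i^*|\le n^{-1/2}$. So before the step, the expected contribution of row $i$ to $\log\det(\R\R^*+\eta)$ is $\E\log(\eta+a+b)+O(n^{-1/2})$. After the step it is
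$$\E\big[t\log(\eta+a/t)+\rho^2\log(\eta+b/\rho^2)\big]\le\E\log(\eta+a+b),$$
by concavity. The final matrix $\R'$ thus satisfies $\E\Phi_\eta(\R)\ge\E\Phi_\eta(\R')-o(1)$.

Let $S'\subset S$ be the set of rows replaced by multiples of $y_i$. Drop $\eta$ on the other rows, which are multiples of coordinate vectors, take a Schur complement, and discard the columns in $I$. This gives
$$\det(\R'\R'^*+\eta)\ge\rho^{-2|S\setminus S'|}\det\Big(\frac1{\rho^2t}\,\Y_{S',S'}\Y_{S',S'}^*+\eta\Big).$$
Passing to a subsequence, assume that $|S|/n\to s\in[1-2\tau,1]$. Then $|S'|/n\to ts$ in probability, and $S'$ is uniformly distributed given its size. By Lemma \ref{lem:sub} and the identity $\int\log u\,\mu_\MP(du)=-1$,
$$2\,\E\Phi_\eta(\R')\ge-s\rho^2\log\rho^2+ts\big(\log(s/\rho^2)-1\big)-o(1).$$
As $s\to1$, the main term tends to $-\log\rho^2-t=2(U(\rho)-\log\rho)$. Insert this in \eqref{eq:low} and let $\tau\to0$.
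\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Integrate the identity
$$\E|U_n-U|=2\,\E(U_n-U)_+-\E(U_n-U)$$
over a disk centered at the origin. By Hadamard's inequality, $\E(U_n-U)_+$ is bounded there uniformly in $n$. So its integral tends to zero, by Lemma \ref{lem:upper}. The average of $\E\,U_n$ over the circle of radius $\rho$ is at least $\log\rho$. Fatou's lemma and Lemma \ref{lem:lower} therefore show that the integral of $\E(U_n-U)$ is at least $-o(1)$.

Hence $U_n\to U$ in $L^1_{\mathrm{loc}}$, in probability. Taking distributional Laplacians, we get $\int f\,d\mu_{\X+\N}\to\int f\,d\mu_\cir$ in probability for every smooth, compactly supported $f$. As $\mu_\cir$ is a probability measure, this is the circular law. \qed

\appendix

\section{Proof of Theorem \ref{thm:equiv} and the corollaries}

\begin{proof}(of Theorem \ref{thm:equiv})
One direction is Theorem \ref{thm:main}. Suppose that $\X$ obeys the circular law, and put $\BS:=\X^*\X$ and $\Sigma:=\E\BS$. The function $s\mapsto\log(e^{2s}+\eta)$ is convex and increasing. So Weyl's majorization inequality gives $\log\det(\BS+\eta)\ge\sum_i\log(|\lambda_i(\X)|^2+\eta)$, and hence
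\begin{equation}\label{eq:weyl}
\liminf_n\tfrac1n\,\E\log\det(\BS+\eta)\ge\int\log|z|^2\,d\mu_\cir=-1\qquad(\eta>0).
\end{equation}

We first show that $x$ is nearly isotropic. By the Cauchy--Binet formula and the bound $n^l/l!\le e^{n\sqrt\eta}\eta^{-l/2}$,
$$\E\det(\BS+\eta)=\frac{n!}{n^n}\sum_{l=0}^n\frac{(n\eta)^l}{l!}\,\mathsf e_{n-l}(\Sigma)\le\frac{n!}{n^n}\,e^{n\sqrt\eta}\det(\Sigma+\sqrt\eta).$$
With Jensen's inequality and \eqref{eq:weyl}, this gives $\tr_n\log(\Sigma+\sqrt\eta)\ge-\sqrt\eta-o(1)$. Since $\tr_n\Sigma\to1$ and $(\sqrt u-1)^2\le u-1-\log u$, we get
$$\tr_n\big((\Sigma+\sqrt\eta)^{1/2}-1\big)^2\le2\sqrt\eta+o(1).$$
As $\eta$ is arbitrary, the Cauchy--Schwarz inequality yields $\|\Sigma-1\|_1=o(n)$.

Let $\nu$ be a subsequential limit of the tight sequence $\E\mu_{\BS}$, and put $g(\eta):=\int(u+\eta)^{-1}\nu(du)$. Define $g_\MP$ in the same way from $\mu_\MP$. Let $a:=x_1(\BS-x_1^*x_1+\eta)^{-1}x_1^*$. By the previous paragraph, $\E a\to g$ along the subsequence. The trace of \eqref{eq:res}, written for $\X$, gives
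$$1-\eta\,\E\tr_n(\BS+\eta)^{-1}=\E\frac a{1+a}\le\frac{\E a}{1+\E a}.$$
Hence $\eta g(1+g)\ge1$, that is, $g\ge g_\MP$.

The function $D(\eta):=\int\log(u+\eta)\,d(\nu-\mu_\MP)$ has derivative $g-g_\MP\ge0$ and tends to zero at infinity. The measures $\E\mu_\BS$ have bounded first moments, so \eqref{eq:weyl} passes to the limit and gives $\lim_{\eta\to0}D(\eta)\ge0$. Thus $D\equiv0$ and $\nu=\mu_\MP$. The bounded differences inequality gives convergence in probability.
\end{proof}

\begin{proof}(of Corollary \ref{cor:iso})
Suppose that the two conditions hold, and put $y:=x/\max(\|x\|,1)$. Then $\E\|y\|^2\to1$ and $\E\|x-y\|^2\le\E\|x\|^2-\E\|y\|^2\to0$. Also
$$n\,\E|\langle y,y'\rangle|^4\le\tau^2+n\,\P(|\langle x,x'\rangle|>\tau).$$
By Lemma \ref{lem:sub} with $p=n$, the matrix $\Y$ obeys the Marchenko--Pastur law. So does $\X$, and Theorem \ref{thm:main} applies.

Conversely, if $\X$ obeys the circular law, then Theorem \ref{thm:equiv} lets us apply Lemma \ref{lem:trunc}. For isotropic $x$, the vector constructed there is $y=\phi x$ with a scalar $0\le\phi\le1$. Hence $\E\|x-y\|^2\to0$ as above, and $\|x\|\to1$ in probability. Isotropy gives
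$$n\,\E|\langle x,x'\rangle-\langle y,y'\rangle|^2\le4\,\E\|x-y\|^2\to0 .$$
The second condition now follows from Lemma \ref{lem:trunc}(ii) and Markov's inequality.
\end{proof}

\begin{proof}(of Corollary \ref{cor:comb})
Let $x$ be a normalized row, so that $\|x\|^2\le2$. The vector $y:=\sqrt{1-1/n}\,(x-\E x)$ satisfies (i) and (iii) of Lemma \ref{lem:trunc}. The overlap of two rows of $\M_n$ is hypergeometric with mean $\lambda=d^2/n$, and its fourth central moment is $O(\lambda+\lambda^2)$. Hence $n\,\E|\langle y,y'\rangle|^4\ll d^{-2}+n^{-1}$. Apply Lemma \ref{lem:sub} with $p=n$, and then Theorem \ref{thm:main}.
\end{proof}

\end{document}
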